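\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\HH}{\mathscr H}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\ez}{\epsilon}
\newcommand{\wto}{\stackrel{*}{\rightharpoonup}}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\title[An Alexandrov-type estimate for multi-bubbles]{A sharp Alexandrov-type estimate for standard multi-bubbles and their dynamical stability}
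\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that standard multi-bubbles are quantitatively rigid as critical points of the perimeter, in every dimension and for every admissible number of bubbles. Let $\Omega$ be a standard $k$-bubble in $\R^n$, $k\le n+1$, with pressures $\kappa$. If a cluster $\E$ has the volumes of $\Omega$, is close to $\Omega$ in $L^1$ and in perimeter, and has distributional mean curvature $H\in L^2$, then, after an isometry,
$$
\Exc(\E)+|\E\Delta\Omega|^2+|\lambda-\kappa|^2\le C\|H-\lambda\|_{L^2}^2\qquad\text{for all pressures }\lambda.
$$
No regularity of $\E$ is assumed. It follows that the least perimeter is an isolated critical value, and that the multiphase volume-preserving mean curvature flat flow converges exponentially to a standard bubble from every bounded initial cluster of almost minimal perimeter.

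The proof extends to clusters the $BV$ spectral-gap argument of Figalli and Zhang. Its other ingredients are a conformal paired calibration, a Reilly formula on the complex of interfaces, and an induction over the junctions that rules out concentration of the excess.
\end{abstract}

\maketitle

\section{Introduction}

Standard bubbles are to clusters what the ball is to a single set. They enclose and separate $k\le n+1$ given volumes in $\R^n$ with least perimeter, as Sullivan conjectured and as has just been proved in full \cite{W,LWXZ}. They are also equilibria: each interface has constant mean curvature, equal to a difference of pressures, and the interfaces meet at $120^\circ$.

For one chamber, Alexandrov's theorem singles out the ball among connected equilibria, and its quantitative forms govern the long-time behavior of volume-preserving flows. With several chambers there are many other equilibria, such as chains of bubbles, so the corresponding questions are local. If a cluster near a standard bubble is almost in equilibrium, how close is it to being standard? And does the gradient flow of the perimeter bring a perturbed standard bubble back to a standard one?

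We first fix the terminology. A \emph{cluster} is a partition $\E=(E_1,\dots,E_q)$ of $\R^n$ in which $E_1,\dots,E_{q-1}$ have finite volume and finite perimeter. Its interfaces are $S_{ij}=\partial^*E_i\cap\partial^*E_j$, with unit normal $\mathbf n_{ij}$ pointing into $E_j$, and we set
$$
P(\E)=\sum_{i<j}\HH^{n-1}(S_{ij}),\qquad \vol(\E)=(|E_i|)_{i<q},\qquad |\E\Delta\F|=\sum_{i<q}|E_i\Delta F_i|.
$$

\begin{defn}\label{def:standard}
Let $n\ge2$ and $2\le q\le n+2$. Let $c_1,\dots,c_q\in\R^{n+1}$ be the vertices of a regular simplex with unit edges centered at the origin, and put
$$
e_{ij}=c_j-c_i,\qquad \Omega_i=\{p\in\Sp^n:\ e_{ij}\cdot p<0\ \text{ for all }j\ne i\}.
$$
A standard bubble is the image of $\Omega=(\Omega_1,\dots,\Omega_q)$ under the stereographic projection from a point $N\in\Omega_q$, followed by a similarity. We denote it again by $\Omega$.
\end{defn}

The multi-bubble theorem is the following statement; see \cite[Theorem 1.1]{W} and \cite[Theorem 1.1 and Lemma 2.4]{LWXZ}. Earlier cases are in \cite{HMRR,MN} and the references there.

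\begin{thm}\label{thm:Sullivan}
For $n\ge2$, $2\le q\le n+2$ and $v\in(0,\infty)^{q-1}$ there is a standard bubble with volumes $v$. Up to isometries and null sets it is the only cluster of least perimeter with these volumes. The least perimeter $I(v)$ is continuous on $[0,\infty)^{q-1}$.
\end{thm}

For a single bubble both questions have been studied in depth. The sharp estimate by the $L^2$-oscillation of the mean curvature was proved for nearly spherical sets in \cite{KM}. It was obtained without a graph assumption in $\R^2$ and $\R^3$ in \cite{JMPS,JMOS}, where it gives the exponential convergence of flat flows. Figalli and Zhang \cite{FZ} then reached all dimensions for $C^1$ domains of small excess. Their key observation is that the spectral-gap argument of Fuglede \cite{Fu} survives in $BV$, so that the boundary need not be a graph.

Less is known for clusters. The perimeter deficit controls the squared distance from the standard double bubble, by \cite{CLM} in the plane and by \cite{Z} in all dimensions. These results concern almost minimizers and give no bound in terms of the first variation. At the linear level, standard double bubbles are nondegenerate \cite{DM}, and all standard bubbles have nonnegative second variation when $n\ge3$ \cite{MX}. Stationary double and triple bubbles with convex chambers are classified in \cite{DT}. Dynamical stability is known for double bubbles under surface diffusion \cite{AAG,GG} and for planar minimal networks under curvature flow \cite{PP}. These three works treat regular perturbations of configurations that have only triple junctions. To our knowledge, both questions have remained open for general standard bubbles, and for weak solutions even in the case of the double bubble in $\R^3$.

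\smallskip

Here we answer both questions for all standard bubbles. We say that $\E$ has \emph{mean curvature $H\in L^2$} if there are functions $H_{ij}=-H_{ji}\in L^2(S_{ij})$ with
\begin{equation}\label{eq:H}
\sum_{i<j}\int_{S_{ij}}\dv_{S_{ij}}X\,d\HH^{n-1}=\sum_{i<j}\int_{S_{ij}}H_{ij}\,X\cdot\mathbf n_{ij}\,d\HH^{n-1}\qquad\forall\,X\in C^1_c(\R^n;\R^n).
\end{equation}
This includes the $120^\circ$ condition in weak form. For $\lambda\in\R^{q-1}$ we put $\lambda_q=0$ and
$$
\|H-\lambda\|^2=\sum_{i<j}\int_{S_{ij}}|H_{ij}-\lambda_i+\lambda_j|^2\,d\HH^{n-1}.
$$
The cluster is \emph{stationary}, with pressures $\lambda$, if this quantity vanishes. Given a standard bubble $\Omega$, lift $\E$ to $\Sp^n$ by the map in Definition~\ref{def:standard}, and let $\nu_{ij}\in\R^{n+1}$ be the unit normal of the lifted interface. The excess of $\E$ with respect to $\Omega$ is
$$
\Exc(\E)=\frac12\sum_{i<j}\int_{S_{ij}}|\nu_{ij}-e_{ij}|^2\,d\HH^{n-1}.
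$$

\begin{thm}\label{thm:main}
Let $n\ge2$, $2\le q\le n+2$, and let $\Omega\subset\R^n$ be a standard bubble with volumes $v$ and pressures $\kappa$. There are $\delta=\delta(n,v)>0$ and $C=C(n,v)$ with the following property. If a cluster $\E$ has mean curvature $H\in L^2$ and
\begin{equation}\label{eq:close}
|\E\Delta\Omega|\le\delta,\qquad P(\E)\le P(\Omega)+\delta,
\end{equation}
then there is an isometry $\Phi$ of $\R^n$ such that, for all $\lambda\in\R^{q-1}$,
\begin{equation}\label{eq:main}
\Exc(\Phi\E)+|\Phi\E\Delta\Omega|^2+|\lambda-\kappa|^2\le C\big(\|H-\lambda\|^2+|\vol(\E)-v|^2\big).
\end{equation}
If $\vol(\E)=v$, then also
\begin{equation}\label{eq:Loj}
|P(\E)-P(\Omega)|\le C\inf_\lambda\|H-\lambda\|^2 .
\end{equation}
\end{thm}

By Lemma~\ref{lem:identity}, \eqref{eq:close} is a small-excess condition. For $q=2$ the theorem is a version of the result of \cite{FZ} for sets of finite perimeter. Our interest is in $q\ge3$, where $\Omega$ itself is singular and has points at which up to $n+1$ chambers meet. The proof does not use Theorem~\ref{thm:Sullivan}. The next two results do.

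\begin{cor}\label{cor:gap}
Let $n$, $q$, $v$ be as in Theorem~\ref{thm:Sullivan}. There is $\delta=\delta(n,v)>0$ such that every stationary cluster with volumes $v$ and perimeter at most $I(v)+\delta$ is a standard bubble.
\end{cor}

The gradient flow of $P$ at fixed volumes moves $S_{ij}$ with normal velocity $-H_{ij}+\lambda_i-\lambda_j$. We use the minimizing movement scheme of \cite{ATW,LS}, with the dissipation for partitions of \cite{BK} and the volume penalization of \cite{MSS}. Let $\E^0$ be a cluster with volumes $v$ whose bubbles are bounded and have Lebesgue-negligible topological boundaries. Given $h>0$, let $\E^{k+1}$ be any minimizer of
\begin{equation}\label{eq:scheme}
P(\E)+\frac1{2h}\sum_{i=1}^q\int_{E_i\Delta E_i^k}\dist(x,\partial E^k_i)\,dx+\frac1{\sqrt h}\sum_{i<q}\big||E_i|-v_i\big|,
\end{equation}
where distances and boundaries are understood in the essential sense. A \emph{flat flow} is a family $\E(t)$ such that, along some sequence $h\to0$, $\E^{\lfloor t/h\rfloor}\to\E(t)$ in $L^1$ for every $t\ge0$.

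\begin{thm}\label{thm:flow}
Let $n$, $q$, $v$ be as in Theorem~\ref{thm:Sullivan}. There are $\delta,c,C>0$, depending only on $n$ and $v$, such that the following holds if $P(\E^0)\le I(v)+\delta$. Flat flows starting from $\E^0$ exist and preserve the volumes. For each of them there is a standard bubble $\Omega_\infty$ with
$$
|\E(t)\Delta\Omega_\infty|^2+P(\E(t))-I(v)\le C\big(P(\E^0)-I(v)\big)e^{-ct}\qquad\forall\,t\ge0 .
$$
\end{thm}

\begin{rem}
The power $2$ is optimal. Replace a small disc in one interface of $\Omega$ by a volume-preserving smooth normal graph of size $s$. Small discs are strictly stable, so the perimeter grows by at least $cs^2$, while $\|H-\kappa\|\le Cs$. Our constants come from a compactness argument and are not explicit.
\end{rem}

The argument has four parts. In Section~\ref{sec:prel} we write the perimeter deficit as the excess minus a bulk term, and derive a similar identity for the first variation. This uses a conformal version of the paired calibrations of \cite{LM}, in the spirit of \cite{FJ,FHLS}.

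In Section~\ref{sec:gap} we prove the spectral gap on the interfaces of $\Omega$ and transfer it to clusters of finite perimeter. As in \cite{FZ}, the boundary is replaced by its height along a family of curves, and both the height and its square are compact in $BV$.

Section~\ref{sec:proof} shows that the excess cannot concentrate. Tentacles are removed by the Michael--Simon inequality, again as in \cite{FZ}. At the junctions we test with dilations about each stratum, a device that goes back to Simon \cite{S}. Folds of the interfaces, which are the reason for the $C^1$ assumption in \cite{FZ}, are removed by a constancy lemma of Allard.

Finally, Section~\ref{sec:flow} derives Theorem~\ref{thm:flow} from \eqref{eq:Loj}, following the strategy of \cite{JMPS}.

\medskip
\noindent{\bf Notation.} We write $m=n-1$. The letters $c,C$ denote positive constants that depend only on $n$ and $v$, and on the cut-off functions fixed at that point. The symbols $dx$, $|E|$ and $\HH^m$ are Euclidean, while $\omega$ and $\sigma$ are the round volume and area on $\Sp^n$. For $z\in\R^{n+1}$ we set $z^\top=z-(z\cdot p)p$. We refer to \cite{M} for sets of finite perimeter.

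\section{Preliminaries}\label{sec:prel}

Fix a standard bubble $\Omega$. After a similarity, $\R^n$ is $\Sp^n\setminus\{N\}$ with the round metric multiplied by $\rho^{-2}$, where
$$
\rho(p)=1+b\cdot p,\qquad b=-N .
$$
Thus $dx=\rho^{-n}d\omega$ and $d\HH^m=w\,d\sigma$, with $w=\rho^{-m}$. Until Section~\ref{sec:flow}, the symbols $\nabla$ and $\dv$ refer to the round metric. We have $c_i\cdot c_j=\frac12(\delta_{ij}-\frac1q)$. Set
$$
t_{ij}(p)=e_{ij}\cdot p,\qquad \psi_i=\max_{1\le j\le q}t_{ij}\ge0,\qquad \kappa_i=-m\,b\cdot e_{iq}.
$$
Then $\overline{\Omega_i}=\{\psi_i=0\}$, and Lemma~\ref{lem:variation} shows that the $\kappa_i$ are the pressures of $\Omega$. The sphere is the disjoint union of the strata
$$
\Sigma_I=\{p:\ \psi_i(p)=0\text{ if and only if }i\in I\},\qquad \emptyset\ne I\subset\{1,\dots,q\}.
$$
In particular $\Sigma_{ij}$ are the interfaces of $\Omega$ and $\Sigma_{ijk}$ are its triple junctions. For a cluster $\E$ we put $\tau_{ij}=\nu_{ij}-e_{ij}$, so that
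\begin{equation}\label{eq:tau}
1-e_{ij}\cdot\nu_{ij}=\tfrac12|\tau_{ij}|^2,\qquad t_{ij}=-p\cdot\tau_{ij}\qquad\text{on }S_{ij}.
\end{equation}
We also define
$$
D(\E)=\sum_{i=1}^q\int_{E_i}(\rho+m)\psi_i\,dx,\qquad \ez(\E)^2=\Exc(\E)+D(\E).
$$
If $Y$ is a Lipschitz tangent field on $\Sp^n$, and either $i<q$ or $Y$ vanishes near $N$, then
\begin{equation}\label{eq:GG}
\int_{E_i}\dv(wY)\,d\omega=\sum_{k\ne i}\int_{S_{ik}}Y\cdot\nu_{ik}\,d\HH^m .
\end{equation}
Indeed, in Euclidean terms this is the divergence theorem for a bounded field with bounded divergence.

Our first lemma relates the excess to the perimeter.

\begin{lem}\label{lem:identity}
For every cluster $\E$,
\begin{equation}\label{eq:identity}
P(\E)-P(\Omega)-\kappa\cdot(\vol(\E)-v)=\Exc(\E)-D(\E).
\end{equation}
Moreover $D(\E)\le C|\E\Delta\Omega|$ and $|\E\Delta\Omega|\le C\big(D(\E)^{1/2}+D(\E)\big)$.
\end{lem}

\begin{proof}
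For $e\in\R^{n+1}$ we have $\dv e^\top=-n\,e\cdot p$, and hence
\begin{equation}\label{eq:div}
\dv(we^\top)=-\rho^{-n}\big(m\,b\cdot e+(\rho+m)\,e\cdot p\big).
\end{equation}
Since $e_{ij}=e_{iq}-e_{jq}$, applying \eqref{eq:GG} to $Y=e_{iq}^\top$ for $i<q$ gives
$$
P(\E)-\Exc(\E)=\kappa\cdot\vol(\E)-\sum_{i<q}\int_{E_i}(\rho+m)t_{iq}\,dx .
$$
As $t_{iq}=\psi_i-\psi_q$, the last sum equals $D(\E)-\int(\rho+m)\psi_q\,dx$. Subtracting the same formula for $\Omega$, for which $\Exc=D=0$, we get \eqref{eq:identity}.

The upper bound on $D$ is clear. For $s$ below some $s_0>0$, the set $\{0<\psi_i<s\}$ stays away from $N$ and has volume at most $Cs$. Hence $|E_i\setminus\Omega_i|\le Cs+D/s$, and we take $s=\min\{s_0,D^{1/2}\}$.
\end{proof}

The next lemma bounds the parts of a cluster that lie in the wrong place.

\begin{lem}\label{lem:misplaced}
Let $\ez=\ez(\E)$. For distinct $i,j,k$ and for $s>0$,
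\begin{equation}\label{eq:misplaced}
\int_{S_{ik}}(t_{ij})_+\,d\HH^m\le C\ez^2,\qquad \int_{\partial^*E_i}\psi_i^2\,d\HH^m\le C\ez^2,
\end{equation}
\begin{equation}\label{eq:tentacle}
|E_i\cap\{\psi_i>s\}|\le C(s)\,\ez^{2n/m}.
\end{equation}
The last two bounds hold also for $q=2$.
\end{lem}

\begin{proof}
Let $z=c_i+c_j$. Then $|z|\le1$, $z\cdot e_{ij}=0$, and $z\cdot e_{ik}=-\frac12$ for $k\ne i,j$. The field $Y=(t_{ij})_+z^\top$ satisfies $\dv Y=-(n+1)(t_{ij})_+\,z\cdot p$, so $|\dv(wY)|\le C\rho^{-n}\psi_i$. If $i=q$, it vanishes near $N$. On $S_{ij}$ we have $Y\cdot\nu_{ij}\le|\tau_{ij}|^2$ by \eqref{eq:tau}. On $S_{ik}$ we have
$$
z\cdot\nu_{ik}\le-\tfrac12+|\tau_{ik}|\le-\tfrac14+|\tau_{ik}|^2 .
$$
Thus \eqref{eq:GG} gives the first bound. The second follows because $\psi_i^2\le|\tau_{ik}|^2+\sum_{j\ne k}(t_{ij})_+$ on $S_{ik}$.

Finally, let $\zeta=\min\{1,(2\psi_i/s-1)_+\}$. By the second bound and the definition of $D$, the function $\zeta\one_{E_i}$ is integrable and has Euclidean total variation at most $C(s)\ez^2$. The Sobolev inequality gives \eqref{eq:tentacle}.
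\end{proof}

We now subtract the calibration from the first variation.

\begin{lem}\label{lem:variation}
Let $\E$ have mean curvature $H\in L^2$, and let $\Pi$ be an orthogonal projection of $\R^{n+1}$. Put $\tilde e_{ij}=\Pi e_{ij}$ and $\eta_{ij}=\nu_{ij}-\tilde e_{ij}$. For every smooth tangent field $X$ vanishing near $N$,
\begin{multline}\label{eq:FV}
\sum_{i<j}\int_{S_{ij}}\Big[(1-\tilde e_{ij}\cdot\nu_{ij})\dv(wX)-w\,\nu_{ij}\cdot\nabla_{\eta_{ij}^\top}X\Big]d\sigma\\
=\sum_{i<j}\int_{S_{ij}}\big[H_{ij}+m\,\tilde e_{ij}\cdot(b+p)\big]\rho^{-n}X\cdot\nu_{ij}\,d\sigma .
\end{multline}
When $\Pi$ is the identity, the last bracket equals $H_{ij}-\kappa_i+\kappa_j+m\,t_{ij}$.
\end{lem}

\begin{proof}
We drop the indices under the sums. Since $P=\sum\int w\,d\sigma$, formula \eqref{eq:H} reads
$$
\sum\int\big[\dv(wX)-w\,\nu\cdot\nabla_\nu X\big]d\sigma=\sum\int H\rho^{-n}X\cdot\nu\,d\sigma .
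$$
For any smooth $\xi$, the field $X\dv\xi-\xi\dv X+\nabla_\xi X-\nabla_X\xi$ is divergence-free. Its flux through $\partial^*E_i$ is therefore zero. Take $\xi=w(\Pi c_i)^\top$ and sum over $i$. Using $\nabla_X\tilde e^\top=-(\tilde e\cdot p)X$ and \eqref{eq:div}, we find
$$
\sum\int\big[(\tilde e\cdot\nu)\dv(wX)-w\,\nu\cdot\nabla_{\tilde e^\top}X\big]d\sigma=-m\sum\int\tilde e\cdot(b+p)\,\rho^{-n}X\cdot\nu\,d\sigma .
$$
The difference of the two formulas is \eqref{eq:FV}.
\end{proof}

The last lemma of this section is a form of Allard's strong constancy lemma \cite{A86}. We include the proof, which follows \cite{DDG}.

\begin{lem}\label{lem:constancy}
Let $u_l$ be nonnegative measures of bounded mass on a ball $B\subset\R^m$. Suppose that
$$
\Big|\int\nabla\varphi\,du_l\Big|\le o(1)\|\nabla\varphi\|_\infty\qquad\text{uniformly in }\varphi\in C_c^\infty(B),
$$
and that $u_l(B\setminus Z_l)\to0$ for compact sets $Z_l$ with $|Z_l|\to0$. Then $u_l\wto0$ in $B$.
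\end{lem}

\begin{proof}
By the Hahn--Banach theorem, $\nabla u_l=\dv T_l$ for matrix-valued measures $T_l$ whose mass tends to zero. After mollifying at a sufficiently small scale, we may assume that $u_l$ and $T_l$ are smooth and that $u_l\to0$ in measure, on any given smaller ball. For a cut-off $\zeta$ we have $\nabla(\zeta u_l)=\dv(\zeta T_l)+g_l$, with $g_l$ bounded in $L^1$. Hence
$$
\zeta u_l=\Delta^{-1}\dv\dv(\zeta T_l)+\Delta^{-1}\dv g_l .
$$
The first term tends to zero in distributions. By the weak $(1,1)$ estimate for singular integrals it also tends to zero in measure, and hence so does the second term. The second term is a convolution with a fixed locally integrable kernel, so it is precompact in $L^1_{\rm loc}$. It therefore tends to zero in $L^1_{\rm loc}$, and $\zeta u_l\to0$ in distributions.
\end{proof}

\section{A spectral gap estimate on clusters of finite perimeter}\label{sec:gap}

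We first study the second variation on $\Sigma=\bigcup_{i<j}\Sigma_{ij}$, and then show that it governs all clusters of small excess. For $n\ge3$, the nonnegativity of the second variation is due to Milman and Xu \cite{MX}, who use a conformal Bochner formula. We need its kernel as well, on the whole energy space, and we give a full proof. The weighted Reilly formula below is of the type introduced in \cite{QX}. A related formula for a Steklov problem on partitions appears in \cite{LWXZ}.

\subsection{The linear problem}
In this subsection $b$ is any vector such that $\rho=1+b\cdot p>0$ on $\overline\Sigma$, because the case $b=0$ will also be needed.

A \emph{field} is a family of functions $f_{ij}=-f_{ji}$ on the sheets $\Sigma_{ij}$, and $\int_\Sigma$ stands for $\sum_{i<j}\int_{\Sigma_{ij}}d\sigma$. A field is \emph{admissible} if $f_{ij}\in H^1(\Sigma_{ij})$ and
\begin{equation}\label{eq:D}
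f_{ij}+f_{jk}+f_{ki}=0\qquad\text{on }\Sigma_{ijk}.
\end{equation}
The outer conormals of the three sheets along $\Sigma_{ijk}$ satisfy $\mu_{ij}+\mu_{jk}+\mu_{ki}=0$. The natural boundary condition associated with \eqref{eq:D} is
\begin{equation}\label{eq:N}
\partial_{\mu_{ij}}f_{ij}=\partial_{\mu_{jk}}f_{jk}=\partial_{\mu_{ki}}f_{ki}\qquad\text{on }\Sigma_{ijk}.
\end{equation}
We use the same words on the flat complexes $\mathbf C_r\times\R^{n'}$. Here $\mathbf C_r\subset\R^{r-1}$ is the union of the interfaces of the conical partition defined by a regular simplex with $r$ vertices.

Two devices will be used repeatedly. First, near a point of $\Sigma_{ijk}$, rotations about the junction identify the three sheets with one half-ball, and a field becomes a triple of functions. Condition \eqref{eq:D} says that their mean vanishes on the flat boundary. Condition \eqref{eq:N} says that their differences have zero normal derivative there.

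Second, let $\mathsf d$ be the distance to the subspaces on which four of the functions $c_i\cdot p$ coincide. These subspaces meet the hyperplane of each sheet in codimension at least two. By the logarithmic Hardy inequality, $u/(\mathsf d\log\mathsf d)$ is square integrable on $\{\mathsf d<\frac1{10}\}$ whenever $u\in H^1$ has bounded support. Cutting off in the variable $\log|\log\mathsf d|$, we obtain Lipschitz functions $0\le\chi_s\le1$ that vanish near $\{\mathsf d=0\}$ and satisfy
\begin{equation}\label{eq:cutoff}
\chi_s\to1\ \text{ a.e.},\qquad \|u\nabla\chi_s\|_{L^2}\to0\quad\text{for all such }u .
\end{equation}

\begin{lem}\label{lem:Reilly}
{\rm(i)} The fields $X\cdot e_{ij}$, with $X$ a smooth tangent field on $\Sp^n$, are dense among admissible fields in the $H^1$ norm.

{\rm(ii)} Let $f\in H^2$ satisfy \eqref{eq:D} and \eqref{eq:N}, and let $W$ be smooth in a neighborhood of $\overline\Sigma$. Then
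\begin{equation}\label{eq:Reilly}
\int_\Sigma W\big((\Delta f)^2-|\nabla^2f|^2-{\rm Ric}(\nabla f,\nabla f)\big)+2\Delta f\,\nabla W\cdot\nabla f+\nabla^2W(\nabla f,\nabla f)=0,
\end{equation}
where derivatives and curvature are those of the sheets. The same holds on $\mathbf C_r\times\R^{n'}$ if $W$ is a Gaussian and the local $H^2$ norms of $f$ grow polynomially.
\end{lem}

\begin{proof}
(i) By \eqref{eq:cutoff} and a partition of unity, it is enough to consider a field supported near a point of $\Sigma_{ij}$ or of $\Sigma_{ijk}$. The first case is clear. In the second, approximate the mean of the triple by smooth functions vanishing near the junction. Approximate the rest by smooth triples with zero sum that, near the junction, depend only on the nearest point of the junction. At each point of the junction, the three values are the products of $e_{ij},e_{jk},e_{ki}$ with one vector $z$ in the plane that they span. Take $X=z^\top$ near the junction. What remains vanishes near the junction and is extended sheet by sheet.

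(ii) For smooth $f$, the integrand $\mathcal R$ in \eqref{eq:Reilly} is the divergence of
$$
Z=W(\Delta f\,\nabla f-\nabla^2f\,\nabla f)+(\nabla W\cdot\nabla f)\nabla f .
$$
The junctions are totally geodesic. Denoting derivatives along them by primes, we get
$$
Z\cdot\mu=W\big(\partial_\mu f\,\Delta'f-\nabla'f\cdot\nabla'\partial_\mu f\big)+\partial_\mu f\,\nabla'W\cdot\nabla'f+(\partial_\mu f)^2\partial_\mu W .
$$
The sum over the three sheets vanishes, because $\partial_\mu f$ is common to them, while the values of $f$ and the conormals add up to zero. Hence $\int\chi\mathcal R+\nabla\chi\cdot Z=0$ if $\chi$ is Lipschitz and supported near a point of a sheet or of a triple junction.

This identity extends to $f\in H^2$: reflect the mean oddly and the differences evenly, and mollify. By a partition of unity it holds for $\chi=\chi_s$, with a further cut-off at infinity in the flat case. Locally $|Z|\le C|\nabla f|(|\nabla f|+|\nabla^2f|)$, so we conclude by \eqref{eq:cutoff} with $u=|\nabla f|$.
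\end{proof}

Consider now the eigenvalue problem
\begin{equation}\label{eq:eigen}
\int_\Sigma\rho^{-m}\nabla f\cdot\nabla\phi=\Lambda\int_\Sigma\rho^{-n}f\phi\qquad\text{for all admissible }\phi .
\end{equation}
Its spectrum is discrete, since the sheets are Lipschitz domains. On each sheet an eigenfield solves $\rho\Delta f-m\nabla\rho\cdot\nabla f=-\Lambda f$, and it satisfies \eqref{eq:N} if it belongs to $H^2$. The kernel consists of the fields $f_{ij}=\alpha_i-\alpha_j$ with $\alpha\in\R^q$, which we call constant.

\begin{lem}\label{lem:eigen}
Let $f\in H^2$ be an eigenfield with $\Lambda>0$. Then $\Lambda\ge m$. If $\Lambda=m$, then $f_{ij}=e_{ij}\cdot A(p+b)$ for a skew-symmetric matrix $A$.
\end{lem}

\begin{proof}
\noindent{\bf Case 1}: $m\ge2$. On each sheet, with metric $g$, we have ${\rm Ric}=(m-1)g$ and $\nabla^2\rho=(1-\rho)g$. With $W=\rho^{1-m}$, the integrand in \eqref{eq:Reilly} becomes
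$$
\tfrac{m-1}m\rho^{-n}(\rho\Delta f-m\nabla\rho\cdot\nabla f)^2-(m-1)\rho^{-m}|\nabla f|^2-\rho^{1-m}\big|\nabla^2f-\tfrac{\Delta f}mg\big|^2 .
$$
Therefore
$$
(m-1)\Big(\frac\Lambda m-1\Big)\int_\Sigma\rho^{-m}|\nabla f|^2=\int_\Sigma\rho^{1-m}\big|\nabla^2f-\tfrac{\Delta f}mg\big|^2,
$$
and $\Lambda\ge m$. If equality holds, then $\nabla^2f=\varphi g$ on each sheet. Taking the divergence shows that $\varphi+f$ is constant there, and so
\begin{equation}\label{eq:affine}
f_{ij}=\beta_{ij}+a_{ij}\cdot p,\qquad a_{ij}\perp e_{ij}.
\end{equation}
Since $\Sigma_{ijk}$ is open in a great sphere of positive dimension, the linear parts $a_{ij}\cdot p$ satisfy \eqref{eq:D} by themselves. They also satisfy \eqref{eq:N}.

\smallskip
\noindent{\bf Case 2}: $m=1$. We first show that for $b=0$ there is no eigenvalue $\Lambda=\alpha^2$ with $0<\alpha<1$. This is clear for $q=2$, where $\Sigma$ is a great circle. Otherwise $\Sigma$ is a theta graph or a tetrahedral net, with arcs of length $\ell=\pi$ or $\ell=\arccos(-\frac13)$ respectively.

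Let $u$ be the derivative of $f_{ij}$ along $\Sigma_{ij}$, oriented so that $\Omega_i$ lies on the left. This does not depend on the order of $i,j$. By \eqref{eq:N}, $u$ is continuous at the vertices, and by \eqref{eq:D} its three outgoing derivatives there add up to zero. Solving $u''=-\alpha^2u$ on each arc, we find that the mean of $u$ over the three neighbors of a vertex is $\cos(\alpha\ell)$ times its value at that vertex. On both graphs the averaging operator has only the eigenvalues $1$ and $\cos\ell$. As $\cos\ell<\cos(\alpha\ell)<1$, $u$ vanishes at the vertices and hence everywhere. Thus $f=0$.

Expanding in the eigenfields for $b=0$, we deduce that $\int_\Sigma(f'')^2\ge\int_\Sigma(f')^2$ for every $f\in H^2$ satisfying \eqref{eq:D} and \eqref{eq:N}. Equality forces \eqref{eq:affine}, with linear parts satisfying \eqref{eq:D} and \eqref{eq:N}.

For general $b$, differentiating $\rho f''-\rho'f'=-\Lambda f$ gives $\rho(f'''+f')=(1-\Lambda)f'$. At a vertex, the three values of $f''=(\partial_\mu\rho\,\partial_\mu f-\Lambda f)/\rho$ add up to zero. Hence
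$$
\int_\Sigma(f'')^2-(f')^2=(\Lambda-1)\int_\Sigma\rho^{-1}(f')^2 ,
$$
and we reach the same conclusion as in Case 1.

\smallskip
It remains to identify the fields \eqref{eq:affine}. By \eqref{eq:D}, the vector $a_{ij}+a_{jk}+a_{ki}$ lies in the plane spanned by $e_{ij}$ and $e_{jk}$. The component of $a_{ij}$ in this plane is $(a_{ij}\cdot\mu_{ij})\mu_{ij}$, so the sum vanishes by \eqref{eq:N}. Thus $a_{ij}=Te_{ij}$ for a linear map $T$ defined on the span of the $e_{ij}$. Since $Te_{ij}\cdot e_{ij}=0$ for all pairs, polarization shows that $T$ extends to a skew-symmetric map $-A$ of $\R^{n+1}$. Inserting \eqref{eq:affine} into the equation with $\Lambda=m$ gives $\beta_{ij}=a_{ij}\cdot b$.
\end{proof}

The hypothesis $f\in H^2$ is removed by an induction that uses Lemma~\ref{lem:eigen} on the links of the junctions.

\begin{lem}\label{lem:regularity}
Let $f$ be locally admissible in an open subset of the closure of $\mathbf C_r\times\R^{n'}$. Suppose that $\int\nabla f\cdot\nabla\phi=\int F\phi$ for all admissible $\phi$ with compact support, where $F\in L^2_{\rm loc}$. Then $f\in H^2_{\rm loc}$ up to the boundary of each sheet. Consequently every eigenfield of \eqref{eq:eigen} belongs to $H^2$.
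\end{lem}

\begin{proof}
Testing \eqref{eq:eigen} with $\rho^m\phi$, we see that the $0$-homogeneous extension of an eigenfield solves such an equation on the cone over $\Sigma$, away from the origin. Near a point of $\Sigma_I$ this cone coincides with a copy of $\mathbf C_{|I|}\times\R^{n+2-|I|}$. So the first assertion for all $r\le r_0$ implies the second whenever at most $r_0$ cells meet at each point.

For $r=2$ the first assertion is interior regularity, and for $r=3$ it follows by odd and even reflection. Let $r\ge4$, and assume it for smaller values. The link of $\mathbf C_r$ is the complex $\Sigma\subset\Sp^{r-2}$ with $q=r$, on which at most $r-1$ cells meet. Its eigenfields for $b=0$ thus belong to $H^2$.

Each eigenfield extends to a harmonic field $u$ on $\mathbf C_r$, homogeneous of degree $\alpha\ge0$, where $\Lambda=\alpha(\alpha+r-4)$. By Lemma~\ref{lem:eigen}, either $u$ is constant or linear on each sheet, or $\alpha>1$. The sheets have dimension $r-2\ge2$, so in both cases $u\in H^2_{\rm loc}$.

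Write $z=(x,y)\in\mathbf C_r\times\R^{n'}$ and $\gamma=e^{-|z|^2/2}$. Let $\mathcal L=-\Delta+z\cdot\nabla$ be the self-adjoint operator of the form $\int\gamma|\nabla f|^2$ on admissible fields. Let $\mathcal P$ be the span of the fields $u(x)Q(|x|^2,y)$, with $u$ as above and $Q$ a polynomial. These fields are locally in $H^2$ and satisfy \eqref{eq:D} and \eqref{eq:N}, so they lie in the domain of $\mathcal L$. The space $\mathcal P$ is dense in $L^2(\gamma)$, by the completeness of the eigenfields of the link and of the Laguerre and Hermite polynomials. It is also a union of finite-dimensional $\mathcal L$-invariant subspaces. Hence it is a core for $\mathcal L$.

On $\mathcal P$, formula \eqref{eq:Reilly} with $W=\gamma$ reads
$$
\int\gamma\,(\mathcal Lf)^2=\int\gamma\,\big(|\nabla^2f|^2+|\nabla f|^2\big).
$$
It follows that the domain of $\mathcal L$ is contained in $H^2_{\rm loc}$.

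Now let $f$ be as in the statement. Away from $\{x=0\}$ the inductive hypothesis applies. Near a point of $\{x=0\}$, take a radial cut-off $\zeta$ centered at that point. Its conormal derivatives vanish, so $\zeta f$ belongs to the domain of $\mathcal L$.
\end{proof}

We return to $b=-N$. For $A$ skew-symmetric, the field $X=(A(p+b))^\top$ satisfies $\mathcal L_Xg_{\Sp^n}=-2(Ab\cdot p)\,g_{\Sp^n}$ and $X\cdot\nabla\rho=-(Ab\cdot p)\rho$. It is therefore a Killing field of the Euclidean metric. Lemmas~\ref{lem:eigen} and~\ref{lem:regularity} now give the spectral gap.

\begin{prop}\label{prop:gap}
Let $f$ be admissible, with $\sum_{j\ne i}\int_{\Sigma_{ij}}\rho^{-n}f_{ij}\,d\sigma=0$ for all $i$. Then
$$
\int_\Sigma w|\nabla f|^2\ge m\int_\Sigma\rho^{-n}f^2 .
$$
Equality holds only if $f_{ij}=X\cdot e_{ij}$ for a Killing field $X$ of $\R^n$.
\end{prop}

\subsection{Clusters of small excess}
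The main point of the next result is \eqref{eq:strong}. It says that no part of the bulk term is lost in tentacles, in folds, or at the junctions.

\begin{prop}\label{prop:blowup}
Let $\E^l$ be clusters with $0<\ez_l=\ez(\E^l)\to0$. Along a subsequence there is an admissible field $f$ such that, as measures on $\Sp^n$,
\begin{align}
\ez_l^{-1}(\one_{E_i^l}-\one_{\Omega_i})\,dx&\wto\sum_{j\ne i}f_{ij}\,\rho^{-n}\,\sigma\llcorner\Sigma_{ij},\label{eq:weak1}\\
\ez_l^{-1}\tau_{ij}^l\,\sigma\llcorner S^l_{ij}&\wto-(\nabla f_{ij}+f_{ij}\,p)\,\sigma\llcorner\Sigma_{ij},\label{eq:weak2}
\end{align}
and
\begin{equation}\label{eq:strong}
\limsup_{l\to\infty}\ez_l^{-2}D(\E^l)\le C\int_\Sigma f^2 .
\end{equation}
\end{prop}

\begin{proof}
We omit the index $l$. By Lemma~\ref{lem:identity}, $|\E\Delta\Omega|\le C\ez$ and $P(\E)\to P(\Omega)$.

\smallskip
\noindent{\bf Step 1: Heights.} Fix $i\ne j$. Write $p=\cos\theta\,y+\sin\theta\,e_{ij}$, with $y$ in the great sphere $\Gamma=\{t_{ij}=0\}$. Let $\nu^h$ be the component of a normal orthogonal to $\partial_\theta$. Since $e_{ij}^\top=\cos\theta\,\partial_\theta$, we have $|\nu^h|\le|\tau_{ij}|$ on $S_{ij}$. Define on $\Gamma$
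$$
L(y)=\ez^{-1}\int_0^{\pi/4}\one_{E_i}\,d\theta,\qquad M(y)=\ez^{-2}\int_0^{\pi/4}\theta\,\one_{E_i}\,d\theta .
$$
Then $L^2\le2M$, and $M$ is bounded in $L^1(\Gamma)$. By \eqref{eq:tau} and \eqref{eq:misplaced},
$$
|DM|(\Gamma)\le C\ez^{-2}\int_{\partial^*E_i}(t_{ij})_+|\nu^h|\,d\sigma\le C .
$$
Thus $M$ converges in $L^1(\Gamma)$ along a subsequence, and $L^2$ is equi-integrable.

If $y_0\in\Gamma\setminus\overline{\Sigma_{ij}}$, then $\psi_i>0$ on $\{y_0\}\times[0,\frac\pi4]$. By \eqref{eq:tentacle}, $L$ and $M$ tend to zero in $L^1$ near $y_0$.

If $y_0\in\Sigma_{ij}$, choose a tube $T=U\times(-s,s)$ around $y_0$ in which $\psi_k\ge c$ for $k\ne i,j$. By Lemma~\ref{lem:misplaced}, these cells $E_k$ have perimeter $O(\ez^2)$ and volume $o(\ez^2)$ in $T$. The height
$$
u(y)=\ez^{-1}\int_{-s}^s(\one_{E_i}-\one_{\Omega_i})\,d\theta
$$
is bounded in $L^1(U)$, and $|Du|(U)\le C\ez^{-1}\int_{\partial^*E_i\cap T}|\nu^h|\,d\sigma\le C$. By a diagonal argument, the heights converge locally in $L^1(\Sigma_{ij})$ to a function $f_{ij}$. By \eqref{eq:tentacle} the limit does not depend on $s$, and $f_{ji}=-f_{ij}$.

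At a point of $S_{ij}$ with $\nu_{ij}\cdot\partial_\theta<0$ we have $|\tau_{ij}|\ge1$. Hence the part of $\partial^*E_i\cap T$ where the outer normal points downward has area $O(\ez^2)$. By slicing, $\one_{E_i}(y,\cdot)$ is nonincreasing on $(-s,s)$ for all $y\in U$ outside a set of measure $O(\ez^2)$. For such $y$ it equals the characteristic function of $(-s,\ez u(y))$. The range $\theta>s$ is negligible by \eqref{eq:tentacle}. So $L\to(f_{ij})_+$ and $M\to\frac12(f_{ij})_+^2$ in measure on $U$. Altogether,
\begin{equation}\label{eq:LM}
L\to(f_{ij})_+\one_{\Sigma_{ij}}\ \text{ in }L^2(\Gamma),\qquad M\to\tfrac12(f_{ij})_+^2\one_{\Sigma_{ij}}\ \text{ in }L^1(\Gamma).
\end{equation}

\smallskip
\noindent{\bf Step 2: Bulk terms.} Outside any neighborhood of $\overline{\Sigma_{ij}}$, the function $\psi_i$ is bounded below on $\{t_{ij}\ge0\}$. By \eqref{eq:tentacle}, the part of $E_i\cap\{t_{ij}>0\}$ lying there has volume $o(\ez^2)$. Since $\psi_i\le\sum_j(t_{ij})_+$, \eqref{eq:LM} gives \eqref{eq:strong}. It also gives
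$$
\ez^{-1}\one_{E_i\cap\{t_{ij}>0\}}\,dx\wto(f_{ij})_+\,\rho^{-n}\,\sigma\llcorner\Sigma_{ij}.
$$
The set $\Omega_j$ is contained in $\{t_{ij}>0\}$ and coincides with it near each point of $\Sigma_{ij}$. Hence $\ez^{-1}\one_{E_i\cap\Omega_j}\,dx$ has the same limit. As $\one_{E_i}-\one_{\Omega_i}=\sum_{j\ne i}(\one_{E_i\cap\Omega_j}-\one_{E_j\cap\Omega_i})$, we obtain \eqref{eq:weak1}.

\smallskip
\noindent{\bf Step 3: The gradient.} Since $P(\E)\to P(\Omega)$, lower semicontinuity shows that the perimeter measure of each $E_i$ converges to that of $\Omega_i$. Any limit of $\sigma\llcorner S_{ij}$ is then bounded by $\sigma\llcorner\partial\Omega_i$ and by $\sigma\llcorner\partial\Omega_j$, hence by $\sigma\llcorner\Sigma_{ij}$. By the Cauchy--Schwarz inequality, along a subsequence the left side of \eqref{eq:weak2} converges to $G_{ij}\,\sigma\llcorner\Sigma_{ij}$ for some $G_{ij}\in L^2$. By \eqref{eq:tau}, $G_{ij}\cdot e_{ij}=0$.

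Let $Y$ be a smooth tangent field supported in a tube $T$, with $Y\cdot e_{ij}=0$ on $\Sigma_{ij}$. Then
$$
\int(\one_{E_i}-\one_{\Omega_i})\dv Y\,d\omega=\int_{S_{ij}}Y\cdot\nu_{ij}\,d\sigma+O(\ez^2).
$$
Divide by $\ez$ and pass to the limit. If $Y\cdot e_{ij}$ vanishes identically, then $Y\cdot\nu_{ij}=Y\cdot\tau_{ij}$, and we get $\int f_{ij}\dv_{\Sigma_{ij}}Y=\int Y\cdot G_{ij}$. If $Y=\varphi\,t_{ij}e_{ij}^\top$, then \eqref{eq:tau} gives $\int\varphi f_{ij}=-\int\varphi\,p\cdot G_{ij}$. Thus $f_{ij}\in H^1(\Sigma_{ij})$ and \eqref{eq:weak2} holds.

\smallskip
\noindent{\bf Step 4: The junction condition.} Let $p_0\in\Sigma_{123}$, say. Let $J$ be the projection onto the plane spanned by $e_{12},e_{23}$, followed by the rotation by $90^\circ$ in that plane. Choose the orientation so that $Je_{ij}=\mu_{ij}$ for $ij=12,23,31$. For $\varphi$ supported near $p_0$ and $i\le3$, set
$$
Y_i=\varphi\,\big[(p_0\cdot p)Jc_i-(Jc_i\cdot p)p_0\big].
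$$
These fields are tangent to $\Sp^n$, and $(Y_i-Y_j)\cdot e_{ij}=0$ identically. The other cells have perimeter $O(\ez^2)$ near $p_0$, so
$$
\sum_{i\le3}\int(\one_{E_i}-\one_{\Omega_i})\dv Y_i\,d\omega=\sum_{i<j\le3}\int_{S_{ij}}(Y_i-Y_j)\cdot\tau_{ij}\,d\sigma+O(\ez^2).
$$
By \eqref{eq:weak1} and \eqref{eq:weak2}, we get $\sum_{i<j\le3}\int_{\Sigma_{ij}}\dv_{\Sigma_{ij}}\big(f_{ij}(Y_i-Y_j)\big)=0$. On $\Sigma_{123}$ we have $(Y_i-Y_j)\cdot\mu_{ij}=-\varphi\,p_0\cdot p$ for the three cyclic pairs. As $\varphi$ is arbitrary, \eqref{eq:D} follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We begin by fixing the isometry. Let $\mathcal K$ be the space of fields $X\cdot e_{ij}$ with $X$ a Killing field of $\R^n$. Choose Killing fields $X^1,\dots,X^K$ that induce a basis of $\mathcal K$. For $\varphi_1,\dots,\varphi_q\in C_c^\infty(\R^n;\R^K)$ put
$$
\mathcal M(\E)=\sum_i\int_{E_i}\varphi_i\,dx,\qquad \mathcal M'(f)=\sum_{i<j}\int_{\Sigma_{ij}}(\varphi_i-\varphi_j)f_{ij}\,\rho^{-n}\,d\sigma .
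$$
Scalar functionals of the form $\mathcal M'$ separate the points of $L^2(\Sigma)$. We can therefore choose the $\varphi_i$ so that $\mathcal M':\mathcal K\to\R^K$ is an isomorphism.

Let $\Phi_z=\exp(\sum z_\beta X^\beta)$. The map $z\mapsto\mathcal M(\Phi_z\Omega)$ has invertible differential at $0$, and $z\mapsto\mathcal M(\Phi_z\E)$ differs from it by $O(|\E\Delta\Omega|)$ in $C^1$ near $0$. If $\delta$ is small, there is thus $z$ with $|z|\le C|\E\Delta\Omega|$ and $\mathcal M(\Phi_z\E)=\mathcal M(\Omega)$. Replacing $\E$ by $\Phi_z\E$, and $\delta$ by $C\delta$, we may assume
\begin{equation}\label{eq:normal}
\mathcal M(\E)=\mathcal M(\Omega).
\end{equation}
By Lemma~\ref{lem:identity}, $\ez(\E)^2\le C\delta$. By the same lemma, both \eqref{eq:main} and \eqref{eq:Loj} follow from
\begin{equation}\label{eq:goal}
\ez(\E)+|\lambda-\kappa|\le C\big(\|H-\lambda\|+|\vol(\E)-v|\big).
\end{equation}

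\subsection{$\lambda$ is close to $\kappa$}\label{sec:lambda}
For $k<q$, fix a field $X_k$ supported near a point of $\Sigma_{kq}$ whose Euclidean flux out of $\Omega_i$ is $\delta_{ik}$, for all $i<q$. By the divergence theorem, its flux out of $E_i$ is $\delta_{ik}+O(\delta)$. Insert $X_k$ into \eqref{eq:FV}, with $\Pi$ the identity, and write
\begin{equation}\label{eq:split}
H_{ij}-\kappa_i+\kappa_j=(H_{ij}-\lambda_i+\lambda_j)+(\lambda_i-\kappa_i)-(\lambda_j-\kappa_j).
\end{equation}
Since the perimeter is bounded, for small $\delta$ we obtain
\begin{equation}\label{eq:lambda}
|\lambda-\kappa|\le C\big(\ez(\E)+\|H-\lambda\|\big).
\end{equation}

Suppose now that \eqref{eq:goal} fails for every choice of $\delta$ and $C$. By \eqref{eq:lambda}, there are clusters $\E^l$ satisfying \eqref{eq:normal} and vectors $\lambda^l$ such that, omitting the index $l$,
\begin{equation}\label{eq:contra}
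0<\ez=\ez(\E)\to0,\qquad \|H-\lambda\|+|\vol(\E)-v|=o(\ez),\qquad \|H-\kappa\|=O(\ez).
\end{equation}
We may also assume that $(\lambda-\kappa)/\ez$ converges to some $\alpha$, with $\alpha_q=0$. We shall prove that $D(\E)=o(\ez^2)$ and $\Exc(\E)=o(\ez^2)$. This is absurd, because their sum is $\ez^2$.

\subsection{The blow-up vanishes}
Let $f$ be given by Proposition~\ref{prop:blowup}. By \eqref{eq:weak1}, \eqref{eq:contra} and \eqref{eq:normal},
\begin{equation}\label{eq:orth}
\sum_{j\ne i}\int_{\Sigma_{ij}}\rho^{-n}f_{ij}\,d\sigma=0\quad\text{for all }i,\qquad \mathcal M'(f)=0 .
\end{equation}
Take $\Pi$ to be the identity in \eqref{eq:FV} and divide by $\ez$. Terms quadratic in $\tau_{ij}$ disappear in the limit, so $\nu_{ij}$ may be replaced by $e_{ij}$ in every term that contains a factor $\tau_{ij}$ or $t_{ij}$. By \eqref{eq:tau}, \eqref{eq:weak2} and \eqref{eq:split}, the field $\phi_{ij}=X\cdot e_{ij}$ satisfies
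$$
\int_\Sigma w\,\nabla f\cdot\nabla\phi-m\rho^{-n}f\phi=\sum_{i<j}(\alpha_i-\alpha_j)\int_{\Sigma_{ij}}\rho^{-n}\phi_{ij}\,d\sigma .
$$
By Lemma~\ref{lem:Reilly}(i) we may take $\phi=f$, and then the right side vanishes by \eqref{eq:orth}. Proposition~\ref{prop:gap} gives $f\in\mathcal K$, and $\mathcal M'(f)=0$ gives $f=0$. From \eqref{eq:strong} we conclude that
\begin{equation}\label{eq:Dsmall}
D(\E)=o(\ez^2).
\end{equation}

\subsection{Tentacles}
By \eqref{eq:misplaced}, the measures
$$
\mathfrak m^l=\ez^{-2}\sum_{i<j}\big(|\tau_{ij}|^2+\psi_i^2+\psi_j^2\big)\,\HH^m\llcorner S_{ij}
$$
have bounded mass. Along a subsequence they converge to a measure $\mathfrak m$ on the compact space $\Sp^n$. It suffices to show that $\mathfrak m=0$. We prove that $\mathfrak m(\Sigma_I)=0$ by induction on $r=|I|$.

Let $r=1$, so that $\Sigma_I=\Omega_k$, and let $S=\bigcup S_{ij}$. The Sobolev inequality of Allard and Michael--Simon \cite[Theorem 7.1]{A72}, \cite{MS} states that
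$$
\HH^m(S\cap\{\zeta\ge1\})\le C\Big(\int_S\zeta\,d\HH^m\Big)^{1/m}\int_S\big(|D\zeta|+\zeta|H|\big)\,d\HH^m
$$
for $0\le\zeta\in C^1_c(\R^n)$, where $D\zeta$ is the Euclidean gradient. Since $S$ has finite area, it extends to functions $\zeta$ that are constant near infinity. Take such a $\zeta$ whose support in $\Sp^n$ is a compact subset of $\Omega_k$. It may equal $1$ near $N$ if $k=q$.

On $\spt\zeta$ we have $\psi_i\ge c$ for $i\ne k$, so $\HH^m(S\cap\spt\zeta)=O(\ez^2)$. By \eqref{eq:contra} and the Cauchy--Schwarz inequality, $\int_S\zeta|H|\,d\HH^m=O(\ez^2)$ as well. Hence $\HH^m(S\cap\{\zeta\ge1\})=O(\ez^{2+2/m})$, and $\mathfrak m(\Omega_k)=0$.

\subsection{No concentration at the junctions}
Let $r\ge2$ and $p_0\in\Sigma_I$. Choose a ball $U$ around $p_0$, away from $N$, in which $\psi_k\ge c$ for all $k\notin I$. Let $\Pi$ be the projection onto the $(r-1)$-dimensional span of $\{e_{ij}:i,j\in I\}$. By induction, $\mathfrak m\llcorner U$ is concentrated on $\{\Pi p=0\}$.

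We use the notation of Lemma~\ref{lem:variation}, and we call $S_{ij}$ \emph{inner} if $i,j\in I$ and \emph{outer} otherwise. On inner interfaces $\eta_{ij}=\tau_{ij}$. Since $\Pi c_k=0$ for $k\notin I$, on outer interfaces $|\tilde e_{ij}|\le1/\sqrt2$, so that $|\eta_{ij}|$ is comparable to $1$. The outer interfaces have area $O(\ez^2)$ in $U$. In both cases $1-\tilde e_{ij}\cdot\nu_{ij}$ is comparable to $|\eta_{ij}|^2$.

We drop the indices, and write $\|\cdot\|_2$ for the $L^2$ norm on the part of $S$ in an arbitrary fixed compact subset of $U$. Let $R=H+m\,\tilde e\cdot(b+p)$ be the bracket on the right of \eqref{eq:FV}. By the above and \eqref{eq:contra},
\begin{equation}\label{eq:F1}
\|\eta\|_2+\|R\|_2=O(\ez),\qquad \big\||\Pi p|\,\eta\big\|_2=o(\ez).
\end{equation}

Fix a cut-off $0\le\zeta\in C_c^\infty(U)$. For distinct $i,j\in I$, apply the divergence theorem in $E_i$ to $\zeta(t_{ij})_+^2e_{ij}^\top$. Its divergence is bounded by $C\psi_i$. On $S_{ik}$ we have $e_{ij}\cdot\nu_{ik}\ge\frac14-|\tau_{ik}|^2$, because $e_{ij}\cdot e_{ik}\ge\frac12$. Also $|t_{ij}|\le|\Pi p|$. Hence
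$$
\frac14\int_{\partial^*E_i}\zeta\,(t_{ij})_+^2\,d\sigma\le CD(\E)+C\ez^2\int\zeta|\Pi p|^2\,d\mathfrak m^l .
$$
In $U$ we have $\psi_i=\max_{j\in I}t_{ij}$. By \eqref{eq:Dsmall} it follows that
\begin{equation}\label{eq:F2}
\int_{\partial^*E_i}\zeta\,\psi_i^2\,d\sigma=o(\ez^2)\qquad\text{for }i\in I .
\end{equation}
Put $\beta=|\tilde e\cdot p|+|\Pi p||\eta|$. On inner interfaces $|\tilde e_{ij}\cdot p|\le\psi_i+\psi_j$, and on outer ones $|\tilde e_{ij}\cdot p|\le C|\Pi p||\eta|$. Thus $\|\beta\|_2=o(\ez)$. In view of \eqref{eq:F2}, to prove that $\mathfrak m$ vanishes near $p_0$ it remains to show that
\begin{equation}\label{eq:remains}
\int_{S\cap U'}|\eta|^2\,d\sigma=o(\ez^2)\qquad\text{for some neighborhood }U'\text{ of }p_0 .
\end{equation}

We test \eqref{eq:FV} with the dilation $X=\zeta\,(\Pi p)^\top$. For a tangent vector $Y$,
$$
\nabla_YX=\zeta\big[(\Pi Y)^\top-|\Pi p|^2Y\big]+(Y\cdot\nabla\zeta)(\Pi p)^\top ,
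$$
and so $\dv(wX)=(r-1)w\zeta+O(|\Pi p|)$. Let $\nu'=\nu-\Pi\nu$. We have
$$
\eta^\top=\eta+(\tilde e\cdot p)p,\qquad |\tilde e\cdot p|\le|\eta|,\qquad |\nu\cdot\Pi p|\le\beta,\qquad \nu\cdot\Pi\eta=1-\tilde e\cdot\nu-|\nu'|^2 .
$$
Therefore
$$
\nu\cdot\nabla_{\eta^\top}X=\zeta\big(1-\tilde e\cdot\nu-|\nu'|^2\big)+O(\beta|\eta|),\qquad |X\cdot\nu|\le C\beta .
$$
Now \eqref{eq:FV} and \eqref{eq:F1} give
\begin{equation}\label{eq:dilation}
\int_Sw\zeta\,\big[(r-2)(1-\tilde e\cdot\nu)+|\nu'|^2\big]\,d\sigma\le C\|\beta\|_2\big(\|\eta\|_2+\|R\|_2\big)=o(\ez^2).
\end{equation}
If $r\ge3$, this proves \eqref{eq:remains}.

\subsection{Removing the folds}
Let $r=2$, say $I=\{1,2\}$, and put $e=e_{12}$. Then \eqref{eq:dilation} gives only $\|\nu'\|_2=o(\ez)$. This does not control folds, where $\nu=-e$, or thin layers of other cells.

Let $X$ be a tangent field supported in a fixed compact subset of $U$, with $X\cdot e=0$ identically. Then $|X\cdot\nu|\le|X||\nu'|$ and $|\nu\cdot\nabla_{\eta^\top}X|\le C\|X\|_{C^1}|\nu'||\eta|$. By \eqref{eq:FV} and \eqref{eq:F1},
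\begin{equation}\label{eq:horizontal}
\Big|\int_S(1-\tilde e\cdot\nu)\dv(wX)\,d\sigma\Big|\le o(\ez^2)\|X\|_{C^1}.
\end{equation}
Use the coordinates $(y,\theta)$ of Proposition~\ref{prop:blowup}, with $y$ ranging in a small coordinate ball $B\subset\R^m$, and write $d\omega=\mathcal J\,dy\,d\theta$. Let $\chi(\theta)\ge0$ be a cut-off with small support, equal to $1$ near $0$. Let $u_l$ be the image under $y$ of the measure
$$
\ez^{-2}\chi\,\mathcal J^{-1}(1-\tilde e\cdot\nu)\,\sigma\llcorner S .
$$
Taking $X=(w\mathcal J)^{-1}\chi(\theta)\varphi(y)\partial_{y_k}$ in \eqref{eq:horizontal}, we see that $u_l$ satisfies the first hypothesis of Lemma~\ref{lem:constancy}.

On $S_{12}\cap\{\nu\cdot e\ge0\}$ we have $1-e\cdot\nu\le|\nu'|^2$, so this set contributes $o(1)$ to the mass of $u_l$. The rest of $S\cap U$ has area $O(\ez^2)$, so its projection has measure $O(\ez^2)$. By inner regularity the second hypothesis holds as well. Hence $u_l\wto0$, which is \eqref{eq:remains}.

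This completes the induction. We have shown that $\mathfrak m=0$, so $\Exc(\E)=o(\ez^2)$. Together with \eqref{eq:Dsmall} this is the desired contradiction, and Theorem~\ref{thm:main} is proved.\qed

\section{Proof of Theorem~\ref{thm:flow}}\label{sec:flow}

All quantities in this section are Euclidean, and $\Omega$ is a standard bubble with volumes $v$.

\subsection{Clusters of almost minimal perimeter}
The following lemma and Theorem~\ref{thm:main} immediately give Corollary~\ref{cor:gap}.

\begin{lem}\label{lem:qualitative}
If $\vol(\E^l)\to v$ and $\limsup P(\E^l)\le I(v)$, then $\E^l\to\Omega$ in $L^1$, up to isometries and a subsequence.
\end{lem}

\begin{proof}
The union of the closed bubbles of a standard bubble is connected. Placing two standard bubbles far apart, we deduce from Theorem~\ref{thm:Sullivan} that $I(u+u')<I(u)+I(u')$ for nonzero $u,u'\in[0,\infty)^{q-1}$.

By the relative isoperimetric inequality in unit cubes, some unit cube contains a definite amount of $\R^n\setminus E_q^l$. After translations, a subsequence thus converges in $L^1_{\rm loc}$ to a cluster $\E$ with $u=\vol(\E)\ne0$. By the coarea formula, we can cut $\E^l$ along spheres that meet $\R^n\setminus E_q^l$ in area $o(1)$, so that the volumes of the inner parts tend to $u$. The continuity of $I$ gives $I(v)\ge I(u)+I(v-u)$, and hence $u=v$. So the convergence holds in $L^1$, and $\E$ is a minimizer.
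\end{proof}

\subsection{One step of the scheme}
Let $\F$ be a cluster with bounded bubbles of positive volume. Let $d_i$ be the signed essential distance from $F_i$, negative inside, and put $\phi_i=\frac12(d_i-\min_kd_k)$. These functions are $1$-Lipschitz, and
$$
\min_i\phi_i=0,\qquad \tfrac12\dist(\cdot,F_i)\le\phi_i\le\dist(\cdot,F_i).
$$
The middle term of \eqref{eq:scheme}, with $\F$ in place of $\E^k$, equals $\mathcal D/h$, where $\mathcal D=\sum_i\int_{E_i}\phi_i\,dx$. This term prevents loss of volume at infinity, so a minimizer $\E$ exists by the direct method.

The next lemma adapts the estimates of \cite{LS,MSS} to partitions, by an infiltration argument as in \cite{L}. We write $\spt E_i$ for the support of $\one_{E_i}dx$.

\begin{lem}\label{lem:step}
There are $r_0,c,C>0$, depending only on $n$ and $q$, such that for all $i$, all $x\in\spt E_i$ and all $r\le r_0\sqrt h$,
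\begin{equation}\label{eq:density}
\phi_i(x)\le C\sqrt h,\qquad |E_i\cap B_r(x)|\ge cr^n,\qquad P(E_i;B_r(x))\le Cr^m .
\end{equation}
Moreover,
\begin{equation}\label{eq:L2}
\sum_i\int_{\partial^*E_i}\phi_i^2\,d\HH^m\le C\mathcal D .
\end{equation}
\end{lem}

\begin{proof}
Let $J\subsetneq\{1,\dots,q\}$, $G=\bigcup_{k\in J}E_k$ and $V(r)=|G\cap B_r(x)|$. Choose $j\notin J$ such that $E_j$ has the largest common boundary with $G$ in $B_r(x)$, and assign $G\cap B_r(x)$ to the cell $j$. For a.e.\ $r$, minimality gives
\begin{equation}\label{eq:compare}
\frac1qP(G;B_r(x))+\frac1h\sum_{k\in J}\int_{E_k\cap B_r(x)}(\phi_k-\phi_j)\,dy\le V'(r)+\frac2{\sqrt h}V(r).
\end{equation}

Suppose that $\phi_i(x)>qK\sqrt h$, with $K\ge4$. One of the numbers $\phi_k(x)$ is zero, so they leave a gap of length $K\sqrt h$ below $\phi_i(x)$. Let $J$ consist of the indices above this gap. For a.e.\ $r\le\sqrt h$, \eqref{eq:compare} yields
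$$
\frac1qP(G;B_r(x))+\frac{K-4}{\sqrt h}V(r)\le V'(r).
$$
By the isoperimetric inequality, $V^{m/n}\le CV'$. Since $V>0$, it follows that $V(r)\ge cr^n$. As $V'(r)\le Cr^m$, we get $K\le C$. This is the first bound in \eqref{eq:density}.

Next take $J=\{i\}$. If $P(E_i;B_r(x))>0$, then $\spt E_j$ meets $B_r(x)$, and so $\phi_j\le C\sqrt h$ in this ball. In all cases we obtain $P(E_i;B_r(x))\le qV'+CV/\sqrt h$. This gives the third bound. For small $r_0$, the isoperimetric inequality again gives $V^{m/n}\le CV'$, and the second bound follows.

Finally, let $x\in\partial^*E_i$ with $\phi_i(x)>0$, and take $r=c'\phi_i(x)$ with $c'$ small. By \eqref{eq:density},
$$
\int_{\partial^*E_i\cap B_r(x)}\phi_i^2\,d\HH^m\le Cr^{n+1}\le C\int_{E_i\cap B_r(x)}\phi_i\,dy .
$$
The Besicovitch covering theorem gives \eqref{eq:L2}.
\end{proof}

In particular the bubbles of $\E$ are bounded. Suppose now that $\F$ was itself produced by the scheme. Every point of $\partial F_i$ lies in the supports of $F_i$ and of another cell. By \eqref{eq:density} and the relative isoperimetric inequality, $P(F_i;B_r(x))\ge cr^m$ at such points for $r\le r_0\sqrt h$. A covering argument then gives $|\{\dist(\cdot,\partial F_i)<s\}|\le CsP(F_i)$ for $s\le r_0\sqrt h$. Therefore
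\begin{equation}\label{eq:L1}
|\E\Delta\F|\le C\big(sP(\F)+\mathcal D/s\big)\qquad\text{for }0<s\le r_0\sqrt h .
\end{equation}

\subsection{Exponential decay}
Let $g_k=P(\E^k)-I(v)$, and let $\mathcal D_k$ be the quantity $\mathcal D$ for the step from $\E^k$ to $\E^{k+1}$. We claim that, if $\delta$ and $h$ are small, then for all $k$
\begin{equation}\label{eq:induction}
\vol(\E^{k+1})=v,\qquad \mathcal D_k\le h(g_k-g_{k+1}),\qquad 0\le g_{k+1}\le C\,\frac{g_k-g_{k+1}}h .
\end{equation}

Assume that $\vol(\E^k)=v$ and $g_k\le\delta$, and write $\E=\E^{k+1}$. Comparison with $\E^k$ gives the second assertion in \eqref{eq:induction}, as well as $P(\E)\le I(v)+\delta$ and $|\vol(\E)-v|\le C\sqrt h$. By the continuity of $I$ we have $g_{k+1}\ge-\delta$ for small $h$, and so $\mathcal D_k\le2\delta h$. By Lemma~\ref{lem:qualitative}, an isometric copy of $\E$ satisfies the hypothesis \eqref{eq:close} of Theorem~\ref{thm:main}.

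As in Section~\ref{sec:lambda}, the map sending $X\in C^1_c$ to its fluxes out of $E_1,\dots,E_{q-1}$ is onto $\R^{q-1}$. By minimality, the first variation of $P+\mathcal D/h$ is bounded by a multiple of these fluxes, so it is a linear function of them. This means that $\E$ has mean curvature
\begin{equation}\label{eq:EL}
H_{ij}=\lambda_i-\lambda_j-\frac{\phi_i-\phi_j}h
\end{equation}
for some $\lambda=\lambda^{k+1}$. Moreover $|\lambda_i|=h^{-1/2}$ whenever $|E_i|\ne v_i$, because the $i$-th penalization term is then differentiable. By \eqref{eq:L2},
$$
\|H-\lambda\|^2\le C\mathcal D_k/h^2\le C\delta/h .
$$
Theorem~\ref{thm:main} gives $|\lambda-\kappa|\le C(\sqrt{\delta/h}+\sqrt h)$. For small $\delta$ and $h$ we get $|\lambda_i|<h^{-1/2}$ for all $i$, and hence $\vol(\E)=v$. Now $g_{k+1}\ge0$ by Theorem~\ref{thm:Sullivan}, and \eqref{eq:Loj} gives the last inequality in \eqref{eq:induction}. The claim follows by induction.

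From \eqref{eq:induction} we obtain $g_k\le g_0(1+ch)^{-k}$. For $k\ge1$ and $\delta\le r_0^2$ we may take $s=\mathcal D_k^{1/2}$ in \eqref{eq:L1}, or let $s\to0$ if $\mathcal D_k=0$. Summing over the steps, we find
\begin{equation}\label{eq:Holder}
|\E^{k'}\Delta\E^k|\le C\sum_{j=k}^{k'-1}\mathcal D_j^{1/2}\le C\sqrt{(k'-k)h\,g_k}\qquad\text{for }1\le k<k' .
\end{equation}
For the first step, $|\E^1\Delta\E^0|\to0$ as $h\to0$, by the first bound in \eqref{eq:density} and because the boundaries of $\E^0$ are negligible.

\subsection{Conclusion}
To pass to the limit we need a bound on the diameter. Suppose that the bubbles of $\E^k$ lie in $\overline B_{R}$, and let $R'=R+h|\lambda^{k+1}|$. On $\{|x|>R'\}$ we have $\phi_q=0$, while for $i<q$ the function $\lambda_i-\phi_i/h$ is negative and radially nonincreasing. Test \eqref{eq:EL} with $X=(|x|-R')_+^2\,x/|x|$. This field is the gradient of a convex function, so its tangential divergence is nonnegative, and
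$$
0\le\sum_{i<q}\int_{E_i^{k+1}}\dv\big((\lambda_i-\phi_i/h)X\big)\,dx .
$$
The integrand is negative on $\{|x|>R'\}$ and zero elsewhere. Hence the bubbles of $\E^{k+1}$ lie in $\overline B_{R'}$. By Theorem~\ref{thm:main}, $|\lambda^{k+1}|\le C+C\sqrt{(g_k-g_{k+1})/h}$, so $\sum_{kh\le T}h|\lambda^{k+1}|\le C(1+T)$. The discrete flows are therefore uniformly bounded on bounded time intervals.

By \eqref{eq:Holder}, the perimeter bound and the Arzel\`a--Ascoli argument, flat flows exist. Every flat flow satisfies $\vol(\E(t))=v$ and, by lower semicontinuity,
$$
P(\E(t))-I(v)\le g_0\,e^{-ct},\qquad |\E(t')\Delta\E(t)|\le C\sqrt{(t'-t)\,g_0}\;e^{-ct/2}\qquad\text{for }0\le t<t' .
$$
Summing over unit time intervals, we see that $\E(t)$ converges in $L^1$ to a cluster $\Omega_\infty$, with $|\E(t)\Delta\Omega_\infty|^2\le Cg_0e^{-ct}$. This cluster has volumes $v$ and perimeter at most $I(v)$. By Theorem~\ref{thm:Sullivan} it is a standard bubble.\qed

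\end{document}
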